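\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ric}{\mathrm{Ric}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nonumthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Embedded CMC Surfaces of Every Handlebody Type \\ Condensing to Networks \\ in Riemannian Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed embedded surface of large constant mean curvature in a closed three-manifold bounds a handlebody. We prove that for a generic metric this is the only topological restriction: every embedded handlebody, however knotted, is isotopic to one whose boundary has constant mean curvature $H$, for each sufficiently large $H$. The surfaces are chains of small spheres along a network of curves, held in position by trees on which the gradient of the scalar curvature pulls. The networks can be made arbitrarily dense, so the whole manifold is a limit of embedded constant mean curvature spheres.
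\end{abstract}

\section{Introduction}

\paragraph*{Background.}
Let $(M,g)$ be a closed, connected, oriented Riemannian three-manifold with scalar curvature $S$. Embedded surfaces in $M$ of large constant mean curvature (CMC) are thin. Rosenberg \cite{rosenberg} proved that such a surface separates $M$ and that its mean convex side has inradius $O(1/H)$. An argument going back to Lawson \cite{lawson} shows that this side is a handlebody. The basic examples are Ye's small spheres near critical points of $S$ \cite{ye} (see also \cite{pacardxu}) and the tubes of Mazzeo and Pacard about closed geodesics \cite{mptubes}.

Butscher and Mazzeo \cite{bm} asked which sets arise as limits of CMC surfaces with $H\to\infty$, and offered networks of geodesics as a first guess. A handlebody is a thickened graph, so their problem contains the following one.

\begin{quote}
{\bf Question:} Which handlebodies in $M$ are, up to isotopy, bounded by CMC surfaces of large mean curvature?
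\end{quote}

In constant curvature the answer is restrictive. If $M$ is flat or hyperbolic, a closed embedded CMC surface lying in a topological ball lifts to the universal cover, and is a round sphere by Alexandrov's theorem. In the round three-sphere, embedded CMC tori are surfaces of rotation \cite{andrewsli} and so are unknotted. For general metrics, min-max methods give surfaces of prescribed constant mean curvature \cite{zhouzhu}, in some versions with control of the genus \cite{chengzhou,gaiali}, but they do not prescribe the isotopy class.

The mechanism we shall use was found in \cite{bm}. Join spheres of radius $r$ by catenoidal necks, as in Kapouleas' construction \cite{kap1}. If the necks on one sphere have radii $r\eps_a$ and point in the directions $n_a$, then the flux formula of \cite{kks} requires
\begin{equation}\label{eqn:balance}
\sum_a \eps_a n_a = -\frac{r^3}{15}\,\nabla S + o(r^3).
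\end{equation}
(The sign is opposite to the one printed in \cite{bm}; it is derived in Proposition \ref{prop:balance}.) Because of the right hand side, a chain of spheres can come to an end. Butscher and Mazzeo used this to build surfaces condensing to segments and rays on the axis of a rotationally symmetric metric. Butscher \cite{butscher} then derived the differential equation which a curved chain must satisfy, and gave a gluing theorem for networks of such curves, along a sequence of radii and under several hypotheses. He left open whether any non-trivial network satisfies them.

\paragraph*{Description of the surfaces.}
Put $V=-S$ and $\eps n=r^2F/30$. Along a chain, \eqref{eqn:balance} is then a discretization of
\begin{equation}\label{eqn:string}
\dot\gamma=\frac{F}{|F|},\qquad \nabla_s F=\nabla V .
\end{equation}
This is Butscher's equation. It describes a heavy inextensible string with tension vector $F$ hanging in the potential $V$. Strings may meet at junctions, where their forces cancel, and may stop at free ends, where $F=0$.

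Attaching a tree to a graph does not change the isotopy class of its regular neighbourhood. So a prescribed graph can be put in equilibrium if the force needed at each of its vertices can be supplied by a hanging tree. In a uniform field a tree pulls in one direction only, and the force of a tree is always orthogonal to any Killing field. The main new point of this paper is that for a generic metric on a closed manifold, \emph{every} force at \emph{every} point can be supplied by a tree. This leads to a complete answer to the Question for generic metrics.

\begin{nonumthm}
Let $M$ be a closed, connected, oriented three-manifold. There is a residual set of smooth metrics on $M$ with the following property. Let $W\subset M$ be any smoothly embedded handlebody, of any genus, and let $\delta>0$. Then for every sufficiently large $H$ there is a smooth embedded surface $\Sigma_H$ of constant mean curvature $H$ such that:
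\begin{itemize}
\item the mean convex side of $\Sigma_H$ is ambient isotopic to $W$;
\item as $H\to\infty$, the surfaces $\Sigma_H$ converge in Hausdorff distance to a finite embedded network of solutions of \eqref{eqn:string} which is $\delta$-dense in $M$.
\end{itemize}
Conversely, for any metric, a closed connected embedded surface of constant mean curvature $H>0$ with $H^2>-2\min\ric$ bounds a handlebody on its mean convex side.
\end{nonumthm}

The converse is the known half of the statement, and its short proof is included for completeness. The examples in constant curvature show that the first half cannot hold for all metrics. For a generic metric, the theorem has the following consequences.

\begin{enumerate}
\item A closed connected surface in $M$ is isotopic to embedded CMC surfaces of arbitrarily large mean curvature if and only if it bounds a handlebody. In particular every knot in $M$ is the core of an embedded CMC torus, and every Heegaard splitting is realized by a CMC surface.
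\item Letting $\delta\to0$, one sees that $M$ itself is a Hausdorff limit of embedded CMC spheres with $H\to\infty$. The same is true of every other handlebody type. Thus fixing the topology does not force a limit set to be one-dimensional.
\item Networks that are more and more dense are distinct. Hence in each of these isotopy classes, the number of embedded surfaces with mean curvature $H$ tends to infinity with $H$.
\end{enumerate}

The proof has two independent parts. In Section \ref{sec:networks} we construct embedded, non-degenerate networks of every type. In Sections \ref{sec:approx}--\ref{sec:finite} we prove that every such network is a limit of CMC surfaces, for all small $r$. This gluing theorem is close in spirit to that of \cite{butscher}, but we need different hypotheses and give a complete proof. It uses the dislocations of Kapouleas \cite{kap2}, weighted spaces as in \cite{mpends}, and the patching argument of \cite{bm}.

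\section{Preliminary Geometric Calculations}

Mean curvature is the sum of the principal curvatures, the space of metrics has the $C^\infty$ topology, and $\cP$ denotes parallel transport. We fix a global frame on $M$, orthonormalize it for the metric at hand, and use it to identify each tangent space with $\R^3$.

\subsection{Strings and Networks}

A \emph{string} is a solution $(\gamma,F)$ of \eqref{eqn:string}. It is determined by its \emph{state} $(p,F)$ at any point where $F\neq0$. Reversing its orientation changes $F$ to $-F$. The quantity $E=V(\gamma)-|F|$ is constant and is called its \emph{level}. A unit speed curve in $\{V>E\}$ is a string of level $E$ exactly when
$$(V-E)\,\nabla_s\dot\gamma=(\nabla V)^\perp ,$$
that is, when it is a reparametrized geodesic of $(V-E)^2g$.

Suppose $\nabla V(q)\neq0$. If $F=sU$, then \eqref{eqn:string} with $\gamma(0)=q$ and $F(0)=0$ becomes
\begin{equation}\label{eqn:free}
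\dot\gamma=\frac{U}{|U|},\qquad U(s)=\int_0^1\cP\,\nabla V(\gamma(\sigma s))\,d\sigma .
\end{equation}
On a short interval $[0,\ell]$ this is a fixed-point problem for $U$ with Lipschitz constant $O(\ell)$. After rescaling the interval to $[0,1]$ it depends smoothly on $(q,\ell)$, even at $\ell=0$. Hence there is a unique solution $\gamma_q$. It is smooth in $(q,s)$, depends continuously on $g$, and has $F=s\nabla V(q)+O(s^2)$. We call $q$ a \emph{free end} of this string.

\begin{defn}\label{def:network}
A \emph{network} is a finite connected graph mapped to $M$, with vertices of valence $1$, $3$ or $4$, not all of valence $1$, satisfying the following conditions.
\begin{itemize}
\item Each edge is a string of positive length. The force $F$ is non-zero except at the vertices of valence $1$, which are free ends.
\item At every other vertex, called a \emph{junction}, the forces of the edges oriented away from it sum to zero, and any two of them make an angle greater than $\pi/3$.
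\end{itemize}
The network is \emph{embedded} if the map is injective.
\end{defn}

Orient the edges so that those with a free end start there, and fix their lengths $L_e$. Let $z$ consist of the positions of all vertices and the initial forces of the edges which do not start at a free end. Then $z$ determines a string along each edge. The \emph{shooting map} $\cS(z)$ records, for each edge, the difference in a chart between the endpoint of its string and its terminal vertex, and for each junction, the sum of the outgoing forces. There are as many equations as unknowns, and the network is a zero $z_0$ of $\cS$. We call it \emph{non-degenerate} if $D\cS(z_0)$ is invertible.

Elements of the kernel of $D\cS(z_0)$ are variations $\xi$ of $\gamma$ and $\Phi$ of $F$ which satisfy
\begin{equation}\label{eqn:jacobi}
\nabla_s\xi=\frac{\Phi^\perp}{|F|},\qquad \nabla_s\Phi=A\xi:=\nabla_\xi\nabla V+R(\dot\gamma,\xi)F
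\end{equation}
on each edge. The endomorphism $A$ is symmetric. At a junction $\xi$ is continuous and the outgoing $\Phi$ sum to zero. At a free end $\xi$ is bounded and $\Phi=O(s)$.

\subsection{Perturbations of the Metric}

The metric $e^{2\varphi}g$ has potential
\begin{equation}\label{eqn:conformal}
V_\varphi=e^{-2\varphi}\big(V+4\Delta\varphi+2|\nabla\varphi|^2\big).
\end{equation}
Thus a conformal change can bend a string without altering the metric along it.

\begin{lemma}\label{lem:steer}
Let $\gamma$ be a string of level $E$ which is an embedded arc, let $I$ be a finite union of compact subarcs of its interior, and let $\mathcal U$ be a neighbourhood of $I$. Let $\gamma'$ be an arc which is $C^1$-close to $\gamma$, is $C^\infty$-close to it along $I$, and is a string of level $E$ elsewhere. Then $\gamma'$ is a string of level $E$ for a metric which is close to $g$ and equal to $g$ outside $\mathcal U$.
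\end{lemma}

\begin{proof}
The normal field $Y=(V-E)\nabla_s\dot\gamma'-(\nabla V)^\perp$ along $\gamma'$ is small and is supported in the part corresponding to $I$. In Fermi coordinates $(s,y)$ about $\gamma'$, let $\varphi$ be $\frac1{32}|y|^2\langle Y,y\rangle$ times a fixed cut-off in $y$. Then \eqref{eqn:conformal} gives $V_\varphi=V+\langle Y,y\rangle+O(|y|^2)$. Along $\gamma'$ the metric, the connection and $V$ are unchanged, while $\nabla V$ is increased by $Y$.
\end{proof}

We call $g$ \emph{non-resonant} if $V$ is a Morse function and, at each local maximum, the eigenvalues $\mu_1,\mu_2,\mu_3$ of $-\nabla^2V$ satisfy
\begin{equation}\label{eqn:nonres}
2\mu_j/\mu_i\neq k(k+1)\qquad\mbox{for all $i\neq j$ and all odd $k\geq1$.}
\end{equation}
Such metrics are dense. Indeed, by \eqref{eqn:conformal}, functions $\varphi$ which are cubic near a point change $dV$ there arbitrarily. By compactness and Sard's theorem, some small $\varphi$ in a finite-dimensional family makes $V$ Morse. Functions $\varphi$ which are quartic near the maxima then change the Hessians arbitrarily without moving these points.

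\section{The Limiting Networks}\label{sec:networks}

A set is $\delta$-dense if every point of $M$ is at distance less than $\delta$ from it. This section proves the following.

\begin{prop}\label{prop:networks}
Let $W\subset M$ be a handlebody and let $\delta>0$. The metrics which admit an embedded, non-degenerate, $\delta$-dense network with regular neighbourhood isotopic to $W$ form an open and dense set.
\end{prop}

\subsection{Forces Supplied by Trees}

A \emph{splitting} of a vector $F\neq0$ is an expression $F=F_1+\dots+F_m$ with $m\in\{2,3\}$, in which any two of the non-zero vectors $-F,F_1,\dots,F_m$ make an angle greater than $\pi/3$. A triple $(g,p,F)$ with $F\neq0$ is \emph{terminal} if the string issuing from $(p,F)$ is an embedded arc which stops at a free end. Set $\cO_0=\emptyset$ and define sets of triples recursively:
\begin{itemize}
\item $\cJ_k$ is the interior of the set of triples for which $F$ has a splitting whose terms are terminal or lie in $\cO_{k-1}$;
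\item $\cO_k$ is the set of triples whose string reaches $\cJ_k$ along an embedded arc of positive length.
\end{itemize}
These sets are open, and $\cJ_k\subset\cO_k\subset\cO_{k+1}$. For fixed $g$, let $\cO(p)$ be the set of $F$ with $(g,p,F)\in\bigcup_k\cO_k$.

A vector $D\in T_pM$ is \emph{stably terminal} if it extends to a continuous family of terminal vectors $D(g',p')$, defined for all $(g',p')$ near $(g,p)$. The definitions give the following rule.

\begin{quote}
$(*)$ Let $F=F_1+F_2$ be a splitting with $F_1\in\cO(p)$. If $F_2$ lies in $\cO(p)$ or is stably terminal, then $(g,p,F)\in\bigcup_k\cJ_k$. In particular $F\in\cO(p)$.
\end{quote}

\begin{prop}\label{prop:forces}
If $g$ is non-resonant, then $\cO(p)=T_pM\setminus\{0\}$ for every $p\in M$.
\end{prop}

\begin{proof}
Let $G$ be the set of points where the conclusion holds.

\paragraph*{Step 1.} \emph{If $\cO(p)$ contains a sphere $\{|F|=\kappa\}$, then $p\in G$.}
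Every $F$ with $0<|F|<\sqrt3\,\kappa$ has a splitting into two vectors of length $\kappa$, so it lies in $\cO(p)$ by $(*)$. Now repeat with $3\kappa/2$ in place of $\kappa$, and so on.

Since spheres are compact, it follows that $G$ is open. Moreover, by $(*)$ all non-zero vectors over $G$ lie in $\bigcup_k\cJ_k$. So $F\in\cO(p)$ whenever the string from $(p,F)$ reaches $G$ along an embedded arc.

\paragraph*{Step 2.} \emph{Suppose that $-D\in\cO(p)$, and that $D$ lies in $\cO(p)$ or is stably terminal. Then $p\in G$.}
Let $\kappa$ be small and let $\mathcal K$ be the set of $F$ with $0<|F|\leq\kappa$ and $|\cos\angle(F,D)|\leq\frac14$. For $F\in\mathcal K$, the expression $F=(F-D)+D$ is a splitting and $F-D\in\cO(p)$. Hence $\mathcal K\subset\cO(p)$.

Now take any $F$ with $|F|=\kappa/3$, and choose $w$ orthogonal to $F$ and $D$ with $|w|=2|F|$. Then $F=(\frac12F+w)+(\frac12F-w)$ is a splitting with both terms in $\mathcal K$. So $F\in\cO(p)$, and Step 1 applies.

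\paragraph*{Step 3.} \emph{Every local maximum $p$ of $V$ lies in $G$.}
Use normal coordinates at $p$ along the eigenvectors $e_i$ of the Hessian. Divide lengths by $\ell$ and forces by $\ell^2$. As $\ell\to0$, the system \eqref{eqn:string} converges smoothly to the Euclidean system with $V=-\frac12\sum\mu_ix_i^2$.

In this limit, the segment from the free end $\pm a e_i$ to the origin is a string. Oriented away from the origin, it has force $\pm\frac12\mu_i(a^2-x_i^2)e_i$. Vary the free end and keep the length fixed. A displacement along $e_i$ moves the other endpoint by the same amount. A displacement along $e_j$, $j\neq i$, gives a bounded solution $y(t)$, where $t=|x_i|/a$, of
$$\big((1-t^2)y'\big)'+\frac{2\mu_j}{\mu_i}\,y=0 .$$
Thus $y$ is a multiple of the Legendre function $P_k$, where $k>0$ and $k(k+1)=2\mu_j/\mu_i$. Since $P_k(0)=0$ only when $k$ is an odd integer, \eqref{eqn:nonres} shows that the endpoint is a local diffeomorphism as a function of the free end.

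Consider a tripod of three such segments, one along each axis, with lengths $a_1,a_2,a_3$. Its total force at the origin is $\sum\pm\frac12\mu_ia_i^2e_i$. This has invertible derivative in the $a_i$, and can be any vector off the coordinate planes. Hence the map from the three free ends and three lengths to the three endpoints and the total force is a local diffeomorphism of $\R^{12}$. This persists for small $\ell$ and for nearby metrics, and the three forces form a splitting of their sum. Therefore, if $\mathcal K'$ is a compact set of vectors off the coordinate planes, then $\{(g,p)\}\times\ell^2\mathcal K'\subset\cJ_1$ for small $\ell$.

By compactness we can choose $\mathcal K'$ so that every unit vector has a splitting into two of its elements. Then $\cO(p)$ contains the sphere of radius $\ell^2$, and Step 1 applies.

\paragraph*{Step 4.} Suppose $G\neq M$, and let $p$ maximize $V$ on the compact set $M\setminus G$. Then $\{V>V(p)\}\subset G$, and $p$ is not a local maximum by Step 3.

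If $\nabla V(p)\neq0$, then for small $\ell$ the map $q\mapsto\gamma_q(\ell)$ is $C^1$-close to the identity near $p$. So there is a stably terminal vector $D=-\ell\nabla V(p)+O(\ell^2)$ at $p$. The string from $(p,-D)$ enters $\{V>V(p)\}$ immediately, so $-D\in\cO(p)$.

If $\nabla V(p)=0$, choose $D$ with $\nabla^2V(D,D)>0$. Both strings from $(p,\pm D)$ enter $\{V>V(p)\}$ immediately, so $\pm D\in\cO(p)$.

In either case Step 2 gives $p\in G$, a contradiction.
\end{proof}

\subsection{Embedded Trees}

An \emph{anchor} with root $(p,F)$ is a tree of strings which satisfies the conditions of Definition \ref{def:network} except at one vertex of valence $1$, where its edge starts in the state $(p,F)$.

\begin{lemma}\label{lem:anchor}
Let $(g,p,F)$ be terminal or lie in some $\cO_k$. Let $Z$ be a finite union of compact smooth arcs, and suppose that an initial segment of the string from $(p,F)$ meets $Z$ at most at $p$. Then there are metrics arbitrarily close to $g$, and equal to $g$ near $Z\cup\{p\}$, for which $(p,F)$ is the root of an embedded anchor meeting $Z$ at most at $p$.
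\end{lemma}

\begin{proof}
Let $\gamma$ be the string from $(p,F)$, let $E$ be its level, and let $I$ be a compact subarc in the interior of the initial segment. The states of level $E$ form a manifold of dimension five. Those whose string meets $Z$ lie in a smooth image of a space of dimension four, parametrized by a point of $Z$, a direction and a length. So any compact piece of a string on which $F\neq0$ can be approximated by strings of the same level which miss $Z$.

\paragraph*{Step 1.} Suppose that the triple is terminal. Move the free end of $\gamma$ slightly within the surface $\{V=E\}$ so that it is not in $Z$. Interpolate along $I$ between $\gamma$ and the string from the new free end, and apply Lemma \ref{lem:steer}. We may thus assume that a final segment of $\gamma$ misses $Z$. Let $I'$ be a compact subarc in its interior. Replace the part of $\gamma$ between $I$ and $I'$ by a nearby string which misses $Z$, interpolate along $I\cup I'$, and apply Lemma \ref{lem:steer} again. The resulting edge is the required anchor.

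\paragraph*{Step 2.} Suppose that the triple lies in $\cO_k$, and argue by induction on $k$. Follow $\gamma$ to $\cJ_k$, taking $I$ before this point. Replace the part after $I$ by a nearby string which misses $Z$, and apply Lemma \ref{lem:steer}. Since $\cJ_k$ is open, the new edge ends at a state $(p',F')$ which has a splitting into terms that are terminal or lie in $\cO_{k-1}$.

Treat these terms one at a time, by Step 1 or the inductive hypothesis. For each term, enlarge $Z$ by the new edge, by the anchors already built at $p'$, and by one arc for each of the other terms still waiting. This arc is the whole string if the term is terminal, and a short initial segment otherwise. Near $p'$ the enlarged set consists of arcs leaving $p'$ in other directions, so the hypothesis on $Z$ holds. A waiting terminal term stays terminal, because the metric is not changed near its string. A waiting term in $\cO_{k-1}$ stays there by openness. The new edge together with these anchors is the required anchor.
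\end{proof}

\subsection{Proof of Proposition \ref{prop:networks}}

Openness follows from the implicit function theorem applied to $\cS$, since the other requirements are stable under $C^1$-small changes of the edges. For density, we start from a non-resonant metric and make finitely many arbitrarily small perturbations.

\paragraph*{Step 1. The core.} Choose a spine of $W$ with vertices of valence at most three, and attach arcs to it until it is $\delta/2$-dense. After a small isotopy it is an embedded graph of short geodesic segments. We can arrange that the edges at a trivalent vertex are nearly orthogonal, and that the angle at a bivalent vertex lies in $(\pi/2,\pi)$.

Replace each segment by the nearby geodesic of $(V-E)^2g$ with the same endpoints, where $-E$ is very large. This gives an isotopic embedded graph of strings, whose forces are $|E|$ times nearly unit vectors.

\paragraph*{Step 2. The anchors.} At a vertex of valence two or three, add the force which balances those already present. It is non-zero and makes an obtuse angle with each of them. At a vertex of valence one, add two forces which balance the given one and make angles $2\pi/3$ with it and with each other.

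By Proposition \ref{prop:forces} all added forces lie in $\bigcup_k\cO_k$, and they remain there for nearby metrics. Apply Lemma \ref{lem:anchor} to each in turn, with $Z$ the union of the core and the anchors already built. The result is an embedded $\delta$-dense network. It collapses onto the core, so its regular neighbourhood is isotopic to $W$.

\paragraph*{Step 3. Non-degeneracy.} We use a conformal perturbation of the kind familiar from the bumpy metric theorem \cite{white}. By Lemma \ref{lem:steer} we may assume that each edge contains an interior interval on which $\nabla_s\dot\gamma\neq0$. On each edge choose a function $\chi\geq0$, not identically zero, supported in this interval. Let $\varphi$ be $\frac{t}{128}\chi(s)|y|^4$ times a cut-off in $y$, in Fermi coordinates about each edge. Then
$$V_\varphi=V+\tfrac t2\chi|y|^2+O(|y|^3).$$
The network remains a network, and in \eqref{eqn:jacobi} the term $A\xi$ is replaced by $A\xi+t\chi\,\xi^\perp$. The determinant of $D\cS(z_0)$ is therefore an entire function of $t$. It suffices to show that it does not vanish when $t$ is not real.

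Let $(\xi,\Phi)$ be a complex element of the kernel for such a $t$. The conditions at the vertices give
$$0=\sum_e\int\frac{d}{ds}\langle\Phi,\bar\xi\rangle\,ds=\sum_e\int\Big(\frac{|\Phi^\perp|^2}{|F|}+\langle A\xi,\bar\xi\rangle+t\chi|\xi^\perp|^2\Big)ds .$$
Taking imaginary parts, $\xi^\perp=0$ where $\chi>0$. On an interval in this set $\xi=a_e\dot\gamma$, and $a_e$ is constant because $\nabla_s\xi\perp\dot\gamma$. The pair $(\dot\gamma,\nabla V)$ solves the linear system for every $t$. Subtracting $a_e$ times this pair leaves a solution with $\xi=0$ on the interval. Its $\Phi$ is parallel and tangent to $\gamma$ there, hence zero, since $\nabla_s\dot\gamma\neq0$.

By uniqueness, $(\xi,\Phi)=a_e(\dot\gamma,\nabla V)$ on the whole edge. At a junction the vectors $a_e\dot\gamma_e$ coincide, while the $\dot\gamma_e$ are not all collinear, so they vanish. Every edge meets a junction, and the kernel is trivial. \hfill\qedsymbol

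\section{The Approximate Solutions}\label{sec:approx}

We now fix an arbitrary metric and prove the gluing theorem.

\begin{thm}\label{thm:gluing}
Let $\Gamma$ be an embedded non-degenerate network in $(M,g)$. For every sufficiently small $r>0$ there is an embedded surface of constant mean curvature $2/r$ whose mean convex side is isotopic to a regular neighbourhood of $\Gamma$. These surfaces converge to $\Gamma$ as $r\to0$.
\end{thm}

From now on, $c$ and $C$ are positive constants independent of $r$ and of all parameters, and $o(1)$ tends to zero with $r$, uniformly in the parameters.

\subsection{The Positions of the Spheres}

Subdivide each edge $e$ into $\lfloor L_e/2r\rfloor$ oriented segments. The vertices of the subdivided graph are called \emph{beads}, indexed by $i$, and the segments are called \emph{necks}, indexed by $a$. We look for centres $p_i,q_a\in M$ and non-zero forces $F_a\in T_{q_a}M$. If $a$ is adjacent to $i$, let $F_{ia}=\pm F_a$, with the plus sign when $a$ starts at $i$, and let $n_{ia}=F_{ia}/|F_a|$. Given parameters $d_{ia},\zeta_i\in\R^3$ with
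\begin{equation}\label{eqn:params}
|d_{ia}|\leq r^{5/4},\qquad|\zeta_i|\leq r^{1/8},
\end{equation}
consider the equations
\begin{equation}\label{eqn:discrete}
p_i=\exp_{q_a}\!\big(r(-n_{ia}+d_{ia})\big),\qquad \sum_a\cP F_{ia}=2r\big(\nabla V(p_i)+\zeta_i\big).
\end{equation}

These can be solved recursively along an edge. Given $p_i$ and $\cP F_{ia}$, the first equation determines $q_a$ and $F_a$ by the implicit function theorem, and then the next bead centre. The second determines the next force. At a free end the second equation supplies the initial force. Starting from the data $z$, we obtain a discrete shooting map $\cS_r(z,d,\zeta)$. It records the mismatch at the end of each edge and the defect in the second equation at each junction.

Fix a small closed ball $B$ about $z_0$ on which
\begin{equation}\label{eqn:newton}
\big|z-z_0-D\cS(z_0)^{-1}\cS(z)\big|\leq\tfrac12|z-z_0| .
\end{equation}

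\begin{lemma}\label{lem:discrete}
For $z\in B$ and $(d,\zeta)$ as in \eqref{eqn:params}, the recursion is defined and depends continuously on the data. The position, force and direction of the $k$-th neck of an edge differ by $o(1)$ from those of the corresponding string at $s=2rk$. In particular $\cS_r=\cS+o(1)$. Furthermore $cr\leq|F_a|\leq C$.
\end{lemma}

\begin{proof}
One step moves $p$ by $2r(F/|F|+o(1))$ and replaces $F$ by $\cP F+2r(\nabla V+o(1))$. This is a consistent one-step scheme for \eqref{eqn:string}, so it converges wherever $|F|$ is bounded below.

Starting from a free end $q$, the $k$-th force is $2rk\,U_k$, where $U_k$ is, up to $o(1)$, the average of the parallel translates of $\nabla V$ at the preceding beads. On a fixed short interval $U_k$ therefore stays close to $\nabla V(q)\neq0$. The polygons are uniformly Lipschitz, and every subsequential limit solves \eqref{eqn:free}. Uniqueness for \eqref{eqn:free} gives uniform convergence of the positions and of the $U_k$ on this interval.
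\end{proof}

A \emph{configuration} is a triple $(z,d,\zeta)$ as in the lemma with $\cS_r(z,d,\zeta)=0$. By \eqref{eqn:newton}, every configuration has $z=z_0+o(1)$. Hence the directions of the necks on any one bead make angles greater than $\pi/3$.

\subsection{The Surfaces}

From here on we use the metric $r^{-2}g$, in which the desired mean curvature is $2$. In normal coordinates $x$ on a ball of bounded radius, this metric is Euclidean up to $O(r^2|x|^2)$, with corresponding bounds on derivatives. The transition maps between such charts differ from Euclidean isometries by $O(r^2)$ in every $C^k$ norm. Given a configuration, put
$$\eps_a=\frac{r^2}{30}|F_a|_g,\qquad\mbox{so that}\qquad cr^3\leq\eps_a\leq Cr^2 .$$

\paragraph*{Step 1.} Take normal coordinates $(y,x_3)\in\R^2\times\R$ at $q_a$, with the third axis along $F_a$, and write $\eps=\eps_a$. Fix a smooth odd function $\sigma$ with $\sigma(\tau)=1$ for $\tau\geq1$. The neck is the surface of revolution
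$$|y|=\rho=\eps\cosh\tau,\qquad x_3=\eps\tau+\sigma(\tau)\big(1-\sqrt{1-\rho^2}\,\big),\qquad\rho\leq\tfrac12 .$$
Its two sheets are close to the unit spheres centred at $(0,0,\pm1)$.

\paragraph*{Step 2.} Take normal coordinates at $p_i$, and let $\theta_{ia}\in\Sph^2$ be the direction of $q_a$. By \eqref{eqn:discrete}, the adjacent sheet of the neck is close to the unit sphere centred at $-d_{ia}$. Over the annulus at distance between $\frac1{20}$ and $\frac15$ from $\theta_{ia}$, it is the radial graph of a function $1+w_{ia}$, with
\begin{equation}\label{eqn:w}
w_{ia}(x)=-\langle d_{ia},x\rangle+O(r^2|\log r|)
\end{equation}
in every $C^k$ norm. Let $\chi_{ia}$ be a fixed rotationally symmetric cut-off about $\theta_{ia}$, equal to $1$ within distance $\frac1{10}$ and to $0$ beyond distance $\frac15$. Outside the discs of radius $\frac1{20}$, the bead is the radial graph of $1+\sum_a\chi_{ia}w_{ia}$. Over these discs it is continued by the necks.

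This defines a closed immersed surface $\tilde\Sigma$, which we orient by the normal $N$ pointing out of the beads.

\section{Estimates of the Mean Curvature of the Approximate Solutions}

Extend $\rho$ from the parts of the necks where $\rho\leq\frac1{20}$ to a function on $\tilde\Sigma$ with values in $[\frac1{20},1]$ elsewhere. After dilation by $1/\rho(x)$, the surface has uniformly bounded geometry near $x$. Fix $\alpha\in(0,1)$, and let $\|u\|_{k,\mu}$ be the supremum over $x$ of $\rho(x)^{-\mu}$ times the $C^{k,\alpha}$ norm of $u$ on the intrinsic ball of radius $\frac1{10}$ about $x$ in the dilated metric. We always take
$$\nu=\tfrac54 .$$

Let $J=\Delta_{\Sph^2}+2$ and $\beta_i=1-\sum_a\chi_{ia}$. For families of vectors $\lambda=(\lambda_i)$ and $b=(b_{ia})$ in $\R^3$, measured in the supremum norm, define a function on $\tilde\Sigma$ by
$$K(\lambda,b)=\beta_i\langle\lambda_i,x\rangle+\sum_aJ\big(\chi_{ia}\langle b_{ia},x\rangle\big)\qquad\mbox{on the $i$-th bead,}$$
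using radial projection. Since $J$ annihilates linear functions, $K(\lambda,b)$ vanishes near the necks.

\begin{prop}\label{prop:mean}
The mean curvature of $\tilde\Sigma$ is $2+K(0,d)+\mathcal E$, where $\|\mathcal E\|_{0,\nu-2}\leq Cr^{3/2}$.
\end{prop}

\begin{proof}
The radial graph of $1+w$ has mean curvature $2-Jw+O(|w|_{C^2}^2+r^2)$. By \eqref{eqn:w}, this gives $\mathcal E=O(r^2|\log r|)$ away from the necks.

On a neck, $|x|\leq C\rho$ and the second fundamental form is $O(1/\rho)$. So replacing the metric by the Euclidean one changes the mean curvature by $O(r^2)$. For $|\tau|\leq2$ the neck is a catenoid perturbed by $O(\eps^2)$ at scale $\eps$, so its Euclidean mean curvature is $O(1)$.

For $|\tau|\geq1$ each sheet is the graph of $\pm(f_1+f_2)$, where $f_1=1-\sqrt{1-\rho^2}$ and $f_2=\eps\arccosh(\rho/\eps)$. Its Euclidean mean curvature is $\rho^{-1}\big(\rho\,\Theta(f_1'+f_2')\big)'$, where $\Theta(t)=t/\sqrt{1+t^2}$. Separately, $f_1$ and $f_2$ give $2$ and $0$. Since $\Theta$ is odd,
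$$\Theta(f_1'+f_2')-\Theta(f_1')-\Theta(f_2')=O\big(f_1'f_2'(f_1'+f_2')\big)=O(\eps\rho+\eps^2/\rho),$$
and this bound is preserved by $\rho\,\partial_\rho$. Hence $\mathcal E=O(r^2+\eps^2/\rho^2)$ on the whole neck, and
$$\rho^{2-\nu}|\mathcal E|\leq C(r^2+\eps^{3/4})\leq Cr^{3/2}.$$
The same bounds hold for the derivatives in the dilated metric.
\end{proof}

\section{The Solution up to Finite-Dimensional Error}

\subsection{The Linear Analysis}

Let $\cL$ be the Jacobi operator of $\tilde\Sigma$.

\begin{prop}\label{prop:linear}
For small $r$ there is a linear map $f\mapsto(u,\lambda,b)$ such that
$$\cL u=f+K(\lambda,b),\qquad\|u\|_{2,\nu}+|\lambda|+|b|\leq C\|f\|_{0,\nu-2}.$$
\end{prop}

\begin{proof}
We solve two model problems and then patch the solutions together.

\paragraph*{Step 1. The catenoid.} The Jacobi operator of the catenoid of radius $\eps$ is
$$J_C=\rho^{-2}\big(\partial_\tau^2+\partial_\theta^2+2\sech^2\tau\big).$$
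It has a right inverse which is bounded from $\|\cdot\|_{0,\nu-2}$ to $\|\cdot\|_{2,\nu}$, uniformly in $\eps$. To see this, scale so that $\eps=1$. On the Fourier modes $0$ and $\pm1$, integrate from $\tau=0$ with zero initial data. The homogeneous solutions are $\tanh\tau$, $1-\tau\tanh\tau$ and $\sech\tau$, $\sinh\tau+\tau\sech\tau$ respectively. So the kernel of variation of constants is $O(e^{|\tau|-|\tau'|})$, which suffices because $\nu>1$. On the remaining modes, the inequality
$$\big(\partial_\tau^2-4+2\sech^2\tau\big)\cosh^\nu\tau\leq(\nu-2)\cosh^\nu\tau$$
provides a barrier for the $L^2(\Sph^1)$ norm of the solution, because $\nu<2$. Solve Dirichlet problems on $|\tau|\leq T$, let $T\to\infty$, and apply the Schauder estimates.

\paragraph*{Step 2. The sphere.} On $\Sph^2$ take as weight the distance $\rho$ to the points $\theta_{ia}$, and suppose $\|f\|_{0,\nu-2}\leq1$. Choose $\lambda_i$ so that $f+\beta_i\langle\lambda_i,x\rangle$ is orthogonal to $\ker J$. Let $v$ be the solution of $Jv=f+\beta_i\langle\lambda_i,x\rangle$ which is orthogonal to $\ker J$. The Green's representation bounds $v$ in $C^{1,\nu-1}$. Choose $b_{ia}$ so that
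$$u=v+\sum_a\chi_{ia}\langle b_{ia},x\rangle$$
vanishes together with its gradient at each $\theta_{ia}$. Then $Ju=f+K(\lambda,b)$ and $\|u\|_{2,\nu}+|\lambda|+|b|\leq C$.

\paragraph*{Step 3. Patching.} Let $\|f\|_{0,\nu-2}\leq1$ on $\tilde\Sigma$. Put $t_1=r^{1/2}$ and $t_2=r^{1/4}$, and let $\eta_j$ be a cut-off which equals $1$ for $\rho\leq t_j$ and $0$ for $\rho\geq2t_j$. After dilation by $1/\rho$, the surface and the metric are $o(1)$-close to the catenoid model where $\rho\leq2t_2$, and to the sphere model where $\rho\geq t_1$. In these regions, therefore, $\cL-J_C$ and $\cL-J$ respectively have norm $o(1)$ between the weighted spaces.

On each neck solve $J_Cv=\eta_2f$ by Step 1, and put $u_1=\eta_2v$. The function $f_2=f-J_Cu_1$ has bounded norm and vanishes for $\rho\leq t_2$. Transfer it to the spheres by radial projection, and solve $Jv'=f_2+K(\lambda,b)$ by Step 2. For $\rho\leq t_2/2$ we have $Jv'=0$, and $v'$ vanishes to first order at the puncture. Interior estimates give $|v'|\leq Ct_2^{\nu-2}\rho^2$ for $\rho\leq t_2/4$, with corresponding bounds on derivatives. Thus $u_2=(1-\eta_1)v'$ satisfies
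$$\|Ju_2-f_2-K(\lambda,b)\|_{0,\nu-2}\leq C(t_1/t_2)^{2-\nu}=o(1).$$
Altogether $\cL(u_1+u_2)=f+K(\lambda,b)$ up to an error of norm $o(1)$, which a Neumann series removes. All the norms are suprema of local quantities, so the constants do not depend on the number of beads.
\end{proof}

\subsection{The Fixed-Point Argument}

Let $\Sigma_u$ be the normal graph of $u$ over $\tilde\Sigma$, and write its mean curvature as
$$H[u]=2+K(0,d)+\mathcal E-\cL u+Q(u).$$
After dilation by $1/\rho$, the graphing function has size $\rho^{\nu-1}\|u\|_{2,\nu}\leq\|u\|_{2,\nu}$. Hence, for functions of small norm,
$$\|Q(u)-Q(u')\|_{0,\nu-2}\leq C\big(\|u\|_{2,\nu}+\|u'\|_{2,\nu}\big)\|u-u'\|_{2,\nu}.$$

\begin{prop}\label{prop:solution}
For small $r$ and every configuration there are $u$, $\lambda$ and $b$, depending continuously on the configuration, such that
$$H[u]-2=K(-\lambda,d-b),\qquad\|u\|_{2,\nu}+|\lambda|+|b|\leq Cr^{3/2}.$$
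\end{prop}

\begin{proof}
Apply Proposition \ref{prop:linear} to $f=\mathcal E+Q(u)$. By Proposition \ref{prop:mean}, the resulting map is a contraction of a ball of radius $Cr^{3/2}$. For fixed $r$ the surfaces $\tilde\Sigma$ and the model solutions vary continuously with the configuration. Uniqueness of the fixed point and the Arzel\`a--Ascoli theorem then give continuity of $\lambda$ and $b$, and of $u$ in $C^2$.
\end{proof}

\section{Solving the Finite-Dimensional Problem}\label{sec:finite}

\subsection{Strategy}

It remains to find a configuration with $b=d$ and $\lambda=0$. The first condition is easy to arrange, since $b$ is much smaller than the range allowed for $d$. The second must be tested at order $r^3$, far below the size of $u$. We therefore test it with the flux identity, in which $u$ enters only with a factor $r^2$.

\subsection{The Balancing Formula}

Let $\Sigma_i$ be the part of $\Sigma_u$ over the $i$-th bead, cut off at the waists $\tau=0$ of its necks. For $\xi\in\R^3$, move $p_i$ along a curve $c(t)$ with initial velocity $\xi$, and define a vector field near the bead by
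$$X(\exp_{p_i}v)=\frac{d}{dt}\Big|_{t=0}\exp_{c(t)}(\cP v).$$
Along radial geodesics this is the Jacobi field with initial value $\xi$ and zero initial derivative. So for $|\xi|=1$ we have $X=\xi+O(r^2)$ in normal coordinates, and $\nabla X=O(r^2)$ in $C^1$. Define $\Psi_i\in\R^3$ by
$$\langle\Psi_i,\xi\rangle=\frac{15}{2\pi r^3}\int_{\Sigma_i}(H[u]-2)\langle X,N\rangle .$$

\begin{prop}\label{prop:balance}
For every configuration, $\Psi_i=-\zeta_i+O(r^{1/4})$.
\end{prop}

\begin{proof}
Span the waists by discs $D_a$ of area $O(\eps_a^2)$, and let $\Omega_i$ be the region bounded by these and $\Sigma_i$. Let $\eta$ be the outward conormal of $\Sigma_i$. The divergence theorem gives
\begin{equation}\label{eqn:flux}
\begin{aligned}
\int_{\Sigma_i}(H[u]-2)\langle X,N\rangle&=\Big(\int_{\Sigma_i}\Div_{\Sigma_i}X-2\int_{\Omega_i}\Div X\Big)\\
&\qquad-\sum_a\Big(\int_{\partial D_a}\langle X,\eta\rangle-2\int_{D_a}\langle X,N\rangle\Big).
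\end{aligned}
\end{equation}

Where $\rho\geq r$, the surface $\Sigma_i$ is a radial graph $1+w$ with $|w|+|\nabla w|\leq C(r^{5/4}+r^2/\rho)$. The rest of it has area $O(r^2)$. Since $\nabla X=O(r^2)$ in $C^1$, replacing $\Omega_i$ by the geodesic ball $B_1(p_i)$ changes the first bracket by $O(r^{13/4})$.

For this ball, the first bracket is the derivative in the direction $\xi$ of the function
\begin{align*}
|\partial B_1(p)|-2|B_1(p)|&=4\pi\Big(1-\frac{r^2S}{18}\Big)-\frac{8\pi}3\Big(1-\frac{r^2S}{30}\Big)+O(r^4)\\
&=\frac{4\pi}3+\frac{2\pi}{15}r^2V(p)+O(r^4).
\end{align*}
The expansion can be differentiated, and a unit displacement has $g$-length $r$. So the first bracket equals $\frac{2\pi}{15}r^3\langle\nabla V(p_i),\xi\rangle+O(r^{13/4})$, where $\nabla V$ is the $g$-gradient, viewed in $\R^3$.

The waist $\partial D_a$ has length $2\pi\eps_a(1+O(r^{3/2}))$, and along it $\eta=n_{ia}+O(r^{3/2})$. Hence the $a$-th term of the sum is
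$$2\pi\eps_a\langle\cP n_{ia},\xi\rangle+O(r^{7/2})=\frac{\pi}{15}r^2\langle\cP F_{ia},\xi\rangle+O(r^{7/2}).$$
By \eqref{eqn:discrete}, the right hand side of \eqref{eqn:flux} is $-\frac{2\pi}{15}r^3\langle\zeta_i,\xi\rangle+O(r^{13/4})$.
\end{proof}

\subsection{Proof of the Main Theorem}

We first prove Theorem \ref{thm:gluing}.

\paragraph*{Existence.} Let $\mathcal D$ be the compact convex set of pairs $(d,\zeta)$ satisfying \eqref{eqn:params}. The configurations form a closed subset of $B\times\mathcal D$. On this subset $(b,\zeta+\Psi)$ is a continuous map, and for small $r$ it takes values in $\mathcal D$ by Propositions \ref{prop:solution} and \ref{prop:balance}. By Tietze's theorem it extends to a continuous map $T:B\times\mathcal D\to\mathcal D$. By \eqref{eqn:newton} and Lemma \ref{lem:discrete},
$$(z,d,\zeta)\longmapsto\big(z-D\cS(z_0)^{-1}\cS_r(z,d,\zeta),\ T(z,d,\zeta)\big)$$
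maps $B\times\mathcal D$ to itself. Brouwer's theorem gives a fixed point.

There $\cS_r=0$, so the fixed point is a configuration, and consequently $b=d$ and $\Psi=0$. Thus $H[u]-2=-\beta_i\langle\lambda_i,x\rangle$ on the $i$-th bead. On the support of $\beta_i$ we have $\langle X,N\rangle=\langle\xi,x\rangle+o(1)|\xi|$. Taking $\xi=\lambda_i$ in the equation $\Psi_i=0$ gives $\lambda_i=0$. So $\Sigma_u$ has constant mean curvature $2$, which is $2/r$ for the metric $g$. It is smooth by elliptic regularity.

\paragraph*{Embeddedness.} Each $\Sigma_i$ is embedded and lies within $o(1)$ of the unit sphere about $p_i$. By Lemma \ref{lem:discrete}, the polygon through the centres converges to $\Gamma$ in $C^1$ on each edge. Since $\Gamma$ is embedded, two beads at bounded distance lie on one edge or on two edges near a common junction.

In the first case, beads $k$ steps apart are at distance $2k(1+o(1))$. In the second, let $v,v'$ be the unit tangents of the two edges at the junction. Beads at $k,l\geq1$ steps from the junction are at distance $2|kv-lv'|(1+o(1))$, and
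$$|kv-lv'|^2\geq kl\,|v-v'|^2,\qquad|v-v'|>1$$
by the angle condition. So non-adjacent centres are at distance at least $2+c$, and their beads are disjoint.

Adjacent beads could meet only near their common neck. The part $|\tau|\leq2$ of the neck is a small perturbation of an embedded piece of a catenoid. For $\pm\tau\geq1$, the surface $\tilde\Sigma$ satisfies $\pm x_3\geq\eps+\frac12\rho^2$, whereas
$$|u|\leq Cr^{3/2}\rho^{5/4}\leq Cr^{3/2}\eps^{-3/8}(\eps+\rho^2)\leq Cr^{3/8}(\eps+\rho^2).$$
So the two sheets stay on opposite sides of the plane $x_3=0$, and $\Sigma_u$ is embedded.

The same estimates apply to $\Sigma_{tu}$ for $0\leq t\leq1$, so $\Sigma_u$ is isotopic to $\tilde\Sigma$. The latter bounds a union of nearly round balls joined along the polygon by short tubes. This is a regular neighbourhood of the polygon, and the polygon is isotopic to $\Gamma$. The convergence of the surfaces to $\Gamma$ follows from that of the polygons. This proves Theorem \ref{thm:gluing}. \hfill\qedsymbol

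\paragraph*{Generic metrics.} There are countably many isotopy classes of handlebodies in $M$. Intersect the open dense sets of Proposition \ref{prop:networks} over these classes and over $\delta=1/k$, $k\in\mathbb N$. The result is a residual set of metrics. For a metric in this set, and any $W$ and $\delta$, Theorem \ref{thm:gluing} with $r=2/H$ gives the surfaces $\Sigma_H$.

\paragraph*{The converse.} We follow \cite{lawson}. Let $\Sigma$ be as in the last statement of the Main Theorem. Cut $M$ along $\Sigma$, and let $W$ be the component adjacent to the mean convex side. In the universal cover of $W$, let $\Sigma'$ be a boundary component lying over that side.

Suppose there are other boundary components. The stabilizer of $\Sigma'$ acts cocompactly on it, so there is a shortest geodesic from $\Sigma'$ to their union. Along this geodesic, the mean curvature $h$ of the surfaces parallel to $\Sigma'$ satisfies $h(0)=H$ and $h'\geq\frac12h^2+\min\ric$. Hence $h$ is strictly increasing. By comparison, the boundary component at the other end has mean curvature of absolute value greater than $H$, which is impossible.

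So the universal cover has connected boundary. This means that $\partial W=\Sigma$ and that $\pi_1(\Sigma)\to\pi_1(W)$ is onto. By the loop theorem and the solution of the Poincar\'e conjecture, $W$ is a handlebody. \hfill\qedsymbol

\end{document}
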